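\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\G{\mathcal{G}}
\def\m{\mathfrak{m}}
\def\eps{\varepsilon}
\def\hr{\hat\rho}

\title{Power-Law Bounds at the Lower Phase Transition\\ of the Contact Process on All Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every infinite transitive graph the critical contact process survives up to time $t$ with probability at most $Ct^{-\kappa}$, for some $\kappa>0$. On amenable graphs $\kappa$ is an absolute constant: it depends neither on the graph, whose growth rate is arbitrary, nor on the infection kernel, which need only be summable. It follows that the infection density vanishes at the threshold at least as fast as a power of $\lambda-\lambda_c$, and that the subcritical relaxation time diverges at most as a power. These are converses to the mean-field bounds of Aizenman and Jung. The main step is an inequality for the local decay exponent of the survival probability: if this exponent is small at one scale, it is at most half as large at the next. No block construction is used.
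\end{abstract}

\tableofcontents

\section{Introduction and statement of the main results}

In the contact process of Harris~\cite{H} an infection heals at rate one and is passed on at a rate proportional to a parameter $\lambda$. Aizenman and Jung~\cite{AJ}, extending \cite{AB,BG2}, showed that on any transitive graph the susceptibility is finite up to the survival threshold $\lambda_c$. They also showed that the transition is at least as abrupt as in mean-field theory. For instance, the infection density is at least of order $\lambda-\lambda_c$ above the threshold. Bounds of this kind leave open whether the density vanishes at $\lambda_c$, a question raised in \cite[Section 5]{AJ}. They also leave open whether the critical behavior obeys power laws at all.

We answer both questions. On every infinite transitive graph:
\begin{enumerate}
\item At $\lambda_c$ the survival probability decays at least as a power of time.
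\item Above $\lambda_c$ the infection density is at most a power of $\lambda-\lambda_c$.
\item Below $\lambda_c$ the relaxation time is at most a power of $1/(\lambda_c-\lambda)$.
\item For amenable graphs the powers in 1.--3.\ are the same for all graphs and all kernels.
\end{enumerate}

Extinction at $\lambda_c$, without a rate, was proved on $\Z^d$ by Bezuidenhout and Grimmett~\cite{BG}; see \cite{BGr,BN} for asymmetric and long-range kernels. It was proved on regular trees in \cite{MSZ}, and on nonamenable groups by Swart~\cite{Sw}. The corresponding statement for unoriented percolation on quasi-transitive graphs was recently announced in \cite{O}. Power laws have been established in two kinds of situations. One is the mean-field regime, which includes trees, highly nonamenable graphs, and $\Z^d$ with $d$ large or with $d>4$ and a spread-out kernel \cite{W,Sch,BW,Sa,HH}. The other is $\Z$, treated by Duminil-Copin, Tassion and Teixeira~\cite{DTT} through planar box-crossing estimates. The argument below uses no planarity, no reflection symmetry, no assumption on volume growth and no diagrammatic condition.

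\subsection{The model and its parameters}

Let $\G=(V,E)$ be an infinite, connected, locally finite graph with a root $o$, and let $\Lambda_R(x)$ be the ball of radius $R$ around $x$. The kernel $J_{x,y}=J_{y,x}\ge0$ is positive on neighbors, zero on the diagonal, and has $|J|=\sum_yJ_{o,y}<\infty$. We assume that the group $\Gamma$ of automorphisms of $\G$ which preserve $J$ acts transitively. For each $x$ fix $\gamma_x\in\Gamma$ with $\gamma_xo=x$.

We use the graphical representation \cite{L}, with healing marks at rate $1$ on each site and arrows from $x$ to $y$ at rate $\lambda J_{x,y}$. For a finite set $S$, let $A^S_t$ be the set of sites reached at time $t$ from $S\times\{0\}$. Then $A_t^{S\cup S'}=A^S_t\cup A^{S'}_t$. We write $\P^S$ for the law of this process and $\zeta$ for its extinction time. By Harris' inequality, events which are increasing in the arrows and decreasing in the marks are positively correlated. With $|C|=\int_0^\infty|A_t|\,dt$, set
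\[
\rho_\lambda(t)=\P^o(\zeta>t),\qquad \theta_+(\lambda)=\P^o(\zeta=\infty),\qquad
\chi(\lambda)=\E^o|C|,\qquad \theta(\lambda,h)=\E^o(1-e^{-h|C|}).
\]
By duality, $\theta_+$ is the density of the upper invariant measure, and $\theta(\lambda,h)$ is the stationary density under spontaneous infection at rate $h$. The threshold $\lambda_c=\sup\{\lambda:\theta_+(\lambda)=0\}$ lies in $(0,\infty)$. We use the following result of \cite{AJ}: for $\lambda<\lambda_c$, $\chi(\lambda)$ is finite and $\rho_\lambda(t)$ decays exponentially.

\subsection{Summary of the main results}

\begin{theorem}\label{thm:main}
For every $\G$ and $J$ as above there are $\kappa\in(0,1/2]$ and $C<\infty$ such that
\begin{equation}\label{eq:main}
\rho_{\lambda_c}(t)\ \le\ C\,t^{-\kappa}\qquad\text{for all }t>0 .
\end{equation}
If $\G$ is amenable, $\kappa$ can be taken to be an absolute constant.
\end{theorem}

\begin{theorem}\label{thm:near}
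With the same $\kappa$, and constants $c,C\in(0,\infty)$ depending on $\G$ and $J$:

(i) for $\lambda\ge\lambda_c$, \ $\theta_+(\lambda)\le C(\lambda-\lambda_c)^{\kappa}$;

(ii) for $\lambda<\lambda_c$, \ $\rho_\lambda(t)\le2\exp\big(-c(\lambda_c-\lambda)^{1/\kappa}\,t\big)$.

\noindent Suppose in addition that $|\Lambda_R(o)|=O(R^d)$ and that $J$ has an exponential moment. Then

(iii) $\theta(\lambda_c,h)\le Ch^{\kappa/(d+2)}$, and $\chi(\lambda)\le C(\lambda_c-\lambda)^{-(d+2)/\kappa}$ for $\lambda<\lambda_c$.
\end{theorem}

Together with \cite{AJ}, part (i) places the order parameter between two powers on every transitive graph:
\[
c\,(\lambda-\lambda_c)\ \le\ \theta_+(\lambda)\ \le\ C\,(\lambda-\lambda_c)^\kappa\qquad\text{as }\lambda\searrow\lambda_c .
\]

\subsection{The key inequality}

Let $T,T'$ be exponential times of rate $a$, independent of each other and of the process. Define
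\begin{equation}\label{eq:delta}
\hr(a)=\P^o(\zeta>T),\qquad
\delta(a)=\frac{d\log\hr}{d\log a}=\frac{\E^o(a\zeta e^{-a\zeta})}{\hr(a)}=\P^o(\zeta\le T+T'\mid\zeta>T),
\end{equation}
where $\zeta=\infty$ contributes zero to the expectation. Thus $\delta(a)>0$ is the local decay exponent at the time scale $1/a$.

The group $\Gamma$ is locally compact. Let $\m$ be a left Haar measure on it, let $w(x)$ be the measure of the stabilizer of $x$, and put $w(\Omega)=\sum_{x\in\Omega}w(x)$. The ratios $w(x)/w(y)$ are $\Gamma$-invariant \cite{BLPS}. We say that $\Omega$ \emph{cuts} $S$ if $S$ meets both $\Omega$ and its complement, and we let $\partial_R\Omega=\{x:\Omega\text{ cuts }\Lambda_R(x)\}$. The proof splits according to the F{\o}lner condition
\begin{equation}\tag{F}
\inf\big\{w(\partial_1\Omega)/w(\Omega):\ \Omega\subset V\text{ finite and nonempty}\big\}=0 .
\end{equation}
If $\G$ is amenable then $w$ is constant \cite{SW}, and (F) holds.

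\begin{theorem}\label{thm:key}
There are absolute constants $M\ge2$ and $0<\kappa\le1/(4M)$ with the following property. If (F) holds and $I\subset(0,\infty)$ is compact, there is $a_0>0$ such that for all $\lambda\in I$ and $a\le a_0$,
\begin{equation}\label{eq:key}
\delta(a)\le\kappa\quad\Longrightarrow\quad\delta(a/M)\le\tfrac12\,\delta(a).
\end{equation}
\end{theorem}

Iterating \eqref{eq:key} shows that a process which decays too slowly at a single scale survives forever. Section~\ref{sec:tools} presents two general tools, and Section~\ref{sec:key} derives Theorem~\ref{thm:key} from them. Section~\ref{sec:analysis} draws the consequences, and treats by a separate argument the case in which (F) fails.

\section{A restart formula and a correlation inequality}\label{sec:tools}

In this section and the next we fix $a$ and \emph{measure time in units of $1/a$}. So $T$ has rate one, and we write $\hr$ and $\delta$ for the quantities in \eqref{eq:delta}. Let $\nu$ be the law of the pair $(T,B)=(T,A^o_T)$ conditioned on $A^o_T\ne\emptyset$. We call $B$ a \emph{child}. Since $\rho$ is decreasing,
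\begin{equation}\label{eq:easy}
\rho(1)\le2\hr,\qquad \nu(T>s)\le e^{-s}.
\end{equation}

The first lemma is a form of the classical restart argument \cite{D,L}. The exponential clock makes it exact, so that the small factor $\hr$ cancels.

\begin{lemma}\label{lem:restart}
Let $F(t,S)\in[0,1]$ be measurable, and let $\mathcal H$ be a measurable set of triples $(t,S,x)$ with $x\in S$. Suppose that
\begin{equation}\label{eq:hyp}
\E\big(F(t+T,A^S_T)\mid A^x_T\neq\emptyset\big)\ \ge\ q\qquad\text{for all }(t,S,x)\in\mathcal H .
\end{equation}
Then, for every finite $S$,
\[
\E^S F(T,A_T)\ \ge\ q\ \P^S\big((T,A_T,x)\in\mathcal H\text{ for some }x\big).
\]
\end{lemma}

\begin{proof}
By inner regularity of Lebesgue measure we may assume that $\{t:(t,S,x)\in\mathcal H\}$ is closed for each $(S,x)$. Put $\tau_0=0$. Let $\sigma_i$ be the first time $t\ge\tau_{i-1}$ at which $(t,A_t,x)\in\mathcal H$ for some $x$, and pick such an $x$ by a fixed rule. Let $\tau_i$ be the time at which the infection started from $(x,\sigma_i)$ dies out.

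Given the past, $\tau_i-\sigma_i$ has the law of $\zeta$ under $\P^o$, so these stopping times do not accumulate. The intervals $[\sigma_i,\tau_i)$ are therefore disjoint and cover all times at which $(t,A_t,x)\in\mathcal H$ for some $x$. By the strong Markov property and the memorylessness of $T$,
\[
\E\big(F(T,A_T);\ \sigma_i\le T<\tau_i\big)\ \ge\ q\,\hr\ \P(\sigma_i\le T)\ =\ q\ \P(\sigma_i\le T<\tau_i).
\]
Now sum over $i$.
\end{proof}

Under the conditioning in \eqref{eq:hyp}, $A^S_T$ contains $A^x_T=\gamma_xB$, where $(T,B)$ has law $\nu$. By a shift of time, the lemma also applies to a process started at any time $t_0$. Below, the \emph{rings} $T_1<T_2<\cdots$ are the points of an independent Poisson process of rate one.

\begin{lemma}\label{lem:hazard}
For every finite $S$:

(i) $\P^S(t<\zeta\le t+1)\le4\delta$ for all $t\ge1$.

(ii) $\int\P^B(\zeta\le n)\,d\nu\le4n\delta$ for all integers $n\ge1$.

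(iii) $\hr(a/M)\ge(1-M\delta)\,\hr(a)$ for all $M\ge1$.

(iv) Let $\nu(B\in\mathcal B)\ge1/2$, and let $k\geq1$ be an integer. With $\P^S$-probability at least $1-2e^{-k/4}$, either $\zeta\le2k$, or at some ring in $(0,2k]$ the process contains a $\Gamma$-translate of a member of $\mathcal B$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:restart} with $\mathcal H$ the set of all triples and $F(t,S)=\P^S(\zeta>T')$. We can take $q=1-\delta$, so
\begin{equation}\label{eq:hazard}
\E^S(\zeta e^{-\zeta})=\P^S(T_1<\zeta\le T_2)\ \le\ \delta\ \P^S(\zeta>T_1).
\end{equation}
Since $se^{-s}\ge1/4$ on $[1,2]$, this gives (i) for $t=1$, and the Markov property gives it for $t\ge1$. For (ii), note that $\int\P^B(\zeta\le1)\,d\nu\le e\int\P^B(\zeta\le T')\,d\nu=e\delta$, and use (i) for the remaining times.

Iterating \eqref{eq:hazard} gives $\P^o(\zeta>T_k)\ge(1-\delta)^{k-1}\hr$. Taking $k$ to be an independent geometric variable of mean $M$ yields (iii).

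For (iv), Lemma~\ref{lem:restart} shows that from any state the probability of being alive at the next ring and containing no such translate is at most $1/2$. So the exceptional probability is at most $2^{-k}+\P(T_k>2k)\le2^{-k}+(2/e)^k$.
\end{proof}

The second tool belongs to the family of conditional correlation inequalities of van den Berg and Kahn \cite{BK} and of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}. A proof by their method is given in Appendix~\ref{app:TP}.

\begin{lemma}\label{lem:TP}
For finite $B\subset S$, any $Y\subset V$ and any $t>0$,
\[
\P^S(\zeta\le t)\ \le\ \P^B(\zeta\le t)\ \frac{\P^S(A_t\cap Y=\emptyset)}{\P^B(A_t\cap Y=\emptyset)} .
\]
\end{lemma}

So a set is much less likely to die than a child which it contains, as soon as there is one target which it is much less likely to miss.

\section{Derivation of the key inequality}\label{sec:key}

The idea is as follows. When $\delta$ is small a child almost never dies. By Harris' inequality it is then nearly certain to reach one predictable side of any given set. We show that an older infection becomes nearly certain to reach \emph{both} sides of many translates of a suitable set, more of them than a child can straddle. Lemma~\ref{lem:TP} converts this into a smaller probability of death.

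Throughout this section we assume (F). We also assume that for all finite $S$
\begin{equation}\label{eq:ND}
\P^S\big(A_T\ne\emptyset\text{ and }A_T\text{ contains no ball }\Lambda_1(x)\big)\le1/4 .
\end{equation}
By Appendix~\ref{app:ND} this holds for $\lambda\in I$ and $a\le a_0$. It is the only way in which $a_0$ enters.

Fix an even integer $N\ge64$ and put
\[
n=3N^2+N+1,\qquad \eps=\delta^{1/(14N)} .
\]
We always take $\delta$ below a threshold which depends only on $N$. The symbol $o(1)$ denotes a quantity which tends to zero with $\delta$, at fixed $N$, uniformly in everything else.

\subsection{Walls}

For a finite set $\Omega$ we call the translates $\gamma\Omega$ \emph{walls}, and we define
\[
W_\Omega(S)=\m\{\gamma\in\Gamma:\ \gamma\Omega\text{ cuts }S\}.
\]
For finite $S$ this is finite, increasing in $S$ and $\Gamma$-invariant. We have $\m\{\gamma:\gamma x=y\}=w(x)$ for all $x,y$. Also, if a ball is cut, then so is a ball of radius one centered in it. Hence
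\begin{equation}\label{eq:ball}
W_\Omega(\Lambda_R(o))=w(\partial_R\Omega)\ \le\ |\Lambda_R(o)|\ w(\partial_1\Omega).
\end{equation}
Moreover,
\begin{equation}\label{eq:pos}
w(\partial_1\Omega)\ \ge\ \max_{x\in\Omega}w(x).
\end{equation}
If $w$ is constant, this holds because $\G$ is infinite and connected. Otherwise every site has a heavier neighbor, so a heaviest site of $\Omega$ lies in $\partial_1\Omega$.

Let $X$ be the random set obtained by running the process for time $N$ from a child $B\sim\nu$. Define
\[
r(\Omega)=\inf\{s\ge0:\ \P(W_\Omega(X)>s)\le1/16\},
\]
so that
\begin{equation}\label{eq:quant}
\P\big(W_\Omega(X)>r(\Omega)\big)\ \le\ \tfrac1{16}\ \le\ \P\big(W_\Omega(X)\ge r(\Omega)\big).
\end{equation}

\begin{lemma}\label{lem:wall}
For every $R$ there is a finite set $\Omega$ with $r(\Omega)>0$ such that $r(\Omega')\ge r(\Omega)/2$ whenever $\Omega'$ agrees with $\Omega$ outside $\partial_R\Omega$.
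\end{lemma}

\begin{proof}
If $\mathcal B$ is a family of nonempty sets, then by \eqref{eq:easy}
\[
\P(X\in\mathcal B)=\P^o(A_{N+T}\in\mathcal B)/\hr\ \le\ 2\sup_S\P^S(A_T\in\mathcal B).
\]
By \eqref{eq:ND} and Lemma~\ref{lem:hazard}(ii), $X$ therefore contains a ball of radius one with probability at least $1/2-4N\delta\ge1/4$. So $r(\Omega)\ge w(\partial_1\Omega)$ for every finite $\Omega$. On the other hand, $X$ lies in some fixed ball with probability at least $15/16$. So $r(\Omega)\le K\,w(\partial_1\Omega)$ by \eqref{eq:ball}, with $K$ independent of $\Omega$.

By (F) we can choose $\Omega_0$ with $2|\Lambda_R(o)|\,r(\Omega_0)<w(\Omega_0)$. As long as $\Omega_i$ fails the inequality in the lemma, replace it by a set $\Omega_{i+1}$ which agrees with it outside $\partial_R\Omega_i$ and has $r(\Omega_{i+1})<r(\Omega_i)/2$. By \eqref{eq:ball},
\[
w(\Omega_0\setminus\Omega_i)\ \le\ \sum_{l<i}|\Lambda_R(o)|\,r(\Omega_l)\ <\ w(\Omega_0).
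\]
Thus every $\Omega_i$ meets $\Omega_0$, and \eqref{eq:pos} gives $r(\Omega_i)\ge\min_{\Omega_0}w>0$. So the procedure stops.
\end{proof}

Choose $R$ so large that
\begin{equation}\label{eq:R}
\int\P^B\big(A_t\not\subset\Lambda_R(o)\text{ for some }t\le n\big)\,d\nu\ \le\ \delta .
\end{equation}
From now on $\Omega$ is the set given by Lemma~\ref{lem:wall} for this $R$, and $r=r(\Omega)$.

\subsection{The spreading estimate}

Call a set $S$ \emph{firm} if $\P^S(\zeta\le N)\le\eps\delta$. Call it \emph{wide} if
\[
\m\big\{\gamma:\ \P^S(A_N\cap\gamma\Omega=\emptyset)\le\eps\ \text{ and }\ \P^S(A_N\subset\gamma\Omega)\le\eps\big\}\ >\ 4r .
\]

\begin{proposition}\label{prop:spread}
There are absolute constants $c,C>0$ such that for all finite $S$ and all $t\ge n-N$,
\[
\P^S\big(A_t\ne\emptyset,\ A_t\text{ is neither firm nor wide}\big)\ \le\ Ce^{-cN}+o(1).
\]
\end{proposition}

\begin{proof}
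By the Markov property it suffices to take $t=n-N$. For $t\le n$ define
\[
u_\gamma(t,S)=\P^S(A_{n-t}\cap\gamma\Omega=\emptyset),\quad
v_\gamma(t,S)=\P^S(A_{n-t}\subset\gamma\Omega),\quad
z(t,S)=\P^S(\zeta\le n-t),
\]
and set all three equal to $1$ for $t>n$. They are decreasing in $S$, and along the process they are martingales on $[0,n]$.

We record two consequences of Harris' inequality. The first is
\begin{equation}\label{eq:uvz}
u_\gamma\,v_\gamma\le z .
\end{equation}
For the second, let $y$ be $u_\gamma$ or $v_\gamma$. Then $\E(y(s+t,A^S_t);A^x_t\ne\emptyset)\le y(s,S)\rho(t)$ for $s+t\le n$, so by Markov's inequality
\begin{equation}\label{eq:persist}
\P\big(s+T\le n,\ \ y(s+T,A^S_T)>16\,y(s,S)\ \big|\ A^x_T\ne\emptyset\big)\ \le\ \tfrac1{16}.
\end{equation}
Finally, by \eqref{eq:easy} and Lemma~\ref{lem:hazard}(ii),
\begin{equation}\label{eq:safe}
\nu\big(T\le N\text{ and }\P^B(\zeta\le n)\le64n\delta\big)\ \ge\ \tfrac78 .
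\end{equation}

\medskip\noindent\emph{Step 1: derived walls.}
For $i=1,\dots,N$ let $\eps_i=\eps^{3(N-i)+2}$. Thus $\eps_{i-1}=\eps^3\eps_i$ and $\eps_N=\eps^2$. For $t\le n-N$ let
\[
\Omega^i_t=\big\{x:\ \nu\big(u_{\rm id}(t+T,\gamma_xB)\le\eps_i\big)\ge\tfrac12\big\},
\]
and for $t>n-N$ let $\Omega^i_t=\Omega$. By invariance, for $t\le n-N$,
\begin{equation}\label{eq:derived}
x\in\gamma\Omega^i_t\quad\Longleftrightarrow\quad\nu\big(u_\gamma(t+T,\gamma_xB)\le\eps_i\big)\ge\tfrac12 .
\end{equation}

Let $t\le n-N$. If $\Lambda_R(x)\subset\Omega$, then by \eqref{eq:R} and \eqref{eq:safe} we have $u_{\rm id}(t+T,\gamma_xB)\le80n\delta\le\eps_i$ with $\nu$-probability at least $13/16$. If $\Lambda_R(x)\cap\Omega=\emptyset$, then $u_{\rm id}(t+T,\gamma_xB)\ge1-16\delta>\eps_i$ with $\nu$-probability at least $15/16$. So $\Omega^i_t$ agrees with $\Omega$ outside $\partial_R\Omega$.

Define
\[
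F_i(t,S)=\P^S\big(W_{\Omega^i_{t+N}}(A_N)\ge r/2\big),\qquad \pi_i(t)=\int F_i(t+T,B)\,d\nu .
\]
By Lemma~\ref{lem:wall} and \eqref{eq:quant}, $\int F_i(t,B)\,d\nu\ge1/16$ for every $t$. Put $b_i=1+3N(i-1)$. Shifting an interval by $s$ changes the integral of a $[0,1]$-valued function by at most $s$. Since $\int T\,d\nu\le1$, this gives
\[
\int_{b_i}^{b_i+N}\E\,\pi_i(t+T')\,dt\ \ge\ \frac N{16}-2\ \ge\ \frac N{32}.
\]
We can therefore fix a deterministic time $t_i\in[b_i,b_i+N]$ with
\begin{equation}\label{eq:ti}
\P\big(\pi_i(t_i+T')\ge\tfrac1{64}\big)\ \ge\ \tfrac1{64}.
\end{equation}

\medskip\noindent\emph{Step 2: collecting walls.}
\emph{Stage $i$} is the time interval $[b_i,b_{i+1}]$. The last stage ends at $n-N$. Let $T^{(1)},\dots,T^{(N)}$ be independent exponential times of rate one, and put $s_i=t_i+N+T^{(i)}$. If $T^{(i)}\le N$, then $s_i$ lies in stage $i$, and we call it an \emph{observation time}. In that case we collect the set
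\[
\mathcal N_i=\big\{\gamma\notin\mathcal D_{i-1}:\ u_\gamma(s_i,A_{s_i})\le\eps_i,\ \ v_\gamma(s_i,A_{s_i})\le\eps^2\big\},
\]
where $\mathcal D_{i-1}=\mathcal N_1\cup\dots\cup\mathcal N_{i-1}$. Otherwise we put $\mathcal N_i=\emptyset$. These sets have finite measure, because $\int(1-u_\gamma(t,S))\,d\m(\gamma)\le w(\Omega)\,\E^S|A_{n-t}|$.

An element $\gamma\in\mathcal N_i$ is \emph{lost} once $u_\gamma(t,A_t)>\eps_i/\eps$ or $v_\gamma(t,A_t)>\eps$ at some time $t\in[s_i,n]$. We say that an \emph{accident} occurs once $z(t,A_t)>\delta^{1/2}$ at some time $t\in[1,n]$, or once more than $1/20$ of the measure of some $\mathcal N_i$ has been lost. In particular, extinction is an accident.

By Doob's maximal inequality, each collected element is lost with conditional probability at most $2\eps$. Combining this with Lemma~\ref{lem:hazard}(i), and Doob's inequality for $z$,
\begin{equation}\label{eq:accident}
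\P(\zeta>1\text{ and an accident occurs})\ \le\ 4n\delta^{1/2}+40N\eps\ =\ o(1).
\end{equation}

Put $p=2^{-13}$ and $q=2^{-21}$, and note that $e^{-N}\le q$. Call stage $i$ \emph{successful} if by its end one of the following holds:
\begin{itemize}
\item[(a)] an accident has occurred;
\item[(b)] $z(s_l,A_{s_l})\le2^{10}n\eps^2\delta$ at some observation time $s_l$;
\item[(c)] $\m(\mathcal D_i)>5r$;
\item[(d)] $\m(\mathcal N_i)\ge qr$.
\end{itemize}

\medskip\noindent\emph{Step 3: given the history up to time $b_i$, stage $i$ is successful with probability at least $q$.}
In this step all probabilities are conditional on that history. We may assume that $\m(\mathcal D_{i-1})\le5r$, and that (a) has probability less than $q$.

Apply Lemma~\ref{lem:restart} from time $t_i$, with the function $F_i$ and with $\mathcal H$ the set of triples for which $\pi_i(t)\ge1/64$. By \eqref{eq:ti},
\begin{equation}\label{eq:cut}
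\P\big(W_{\Omega^i_{s_i}}(A_{s_i})\ge r/2\big)\ \ge\ \tfrac1{64}\big(\tfrac1{64}-q-e^{-N}\big)\ \ge\ p .
\end{equation}

Let $\Pi$ be an independent Poisson process on $\Gamma$ with intensity $4\m/r$. Given $\Pi$, let $\mathcal H'$ be the set of triples $(s,S,x)$ with $s\le n-N$ and $x\in S$ which satisfy one of two conditions:
\begin{itemize}
\item[(H1)] for some $\gamma\in\Gamma$, \ $u_\gamma(s,S)\le\eps^2\eps_i$ and $x\notin\gamma\Omega^i_s$;
\item[(H2)] $z(s,S)\le\delta^{1/2}$, and for some $\gamma\in\Pi\setminus\mathcal D_{i-1}$, \ $u_\gamma(s,S)>\eps^2\eps_i$ and $x\in\gamma\Omega^i_s$.
\end{itemize}
Let $F'(s,S)$ be the indicator of the event that either $z(s,S)\le2^{10}n\eps^2\delta$, or some $\gamma\in\Pi\setminus\mathcal D_{i-1}$ has $u_\gamma(s,S)\le\eps_i$ and $v_\gamma(s,S)\le\eps^2$. We claim that $F'$ and $\mathcal H'$ satisfy \eqref{eq:hyp} with the constant $1/4$. To see this, condition on $A^x_T=\gamma_xB\ne\emptyset$.

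Under (H1), by \eqref{eq:derived}, \eqref{eq:safe} and \eqref{eq:persist}, the following hold together with probability at least $\frac12-\frac18-\frac1{16}$:
\[
u_\gamma(s+T,\gamma_xB)>\eps_i,\qquad T\le N,\qquad\P^B(\zeta\le n)\le64n\delta,\qquad u_\gamma(s+T,A^S_T)\le16\eps^2\eps_i .
\]
Lemma~\ref{lem:TP} with $Y=\gamma\Omega$ then gives $z(s+T,A^S_T)\le64n\delta\cdot16\eps^2$.

Under (H2), \eqref{eq:uvz} gives $v_\gamma(s,S)\le\delta^{1/2}/(\eps^2\eps_i)\le\eps^3$. By \eqref{eq:derived} and \eqref{eq:persist}, with probability at least $\frac12-\frac1{16}$ we have both $u_\gamma(s+T,A^S_T)\le\eps_i$ and $v_\gamma(s+T,A^S_T)\le16\eps^3\le\eps^2$. This proves the claim.

Now suppose that the event in \eqref{eq:cut} occurs, that $T^{(i)}\le N$, and that there is no accident by the end of the stage. This has probability at least $p/2$. Consider those $\gamma$ for which $\gamma\Omega^i_{s_i}$ cuts $A_{s_i}$. They have measure at least $r/2$.

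If one of them has $u_\gamma(s_i,A_{s_i})\le\eps^2\eps_i$, then (H1) holds for some $x\in A_{s_i}$. Otherwise, since $\eps_{i-1}/\eps=\eps^2\eps_i$, all those among them which lie in $\mathcal D_{i-1}$ have been lost. The lost elements have measure at most $5r/20$, so a set of measure at least $r/4$ lies outside $\mathcal D_{i-1}$. With probability at least $1/2$ this set contains a point of $\Pi$, and then (H2) holds for some $x\in A_{s_i}$. Altogether,
\[
\P\big((s_i,A_{s_i},x)\in\mathcal H'\text{ for some }x\big)\ \ge\ p/4 .
\]
Apply Lemma~\ref{lem:restart} from time $t_i+N$ for fixed $\Pi$, and average over $\Pi$. This gives
\[
\P\big(F'(s_i,A_{s_i})=1,\ T^{(i)}\le N\big)\ \ge\ p/16-e^{-N}\ \ge\ 8q .
\]
Whether the stage is successful does not depend on $\Pi$. If it is not successful, the last event requires $\Pi$ to meet $\mathcal N_i$, whose measure is then less than $qr$. This has probability at most $4q$. So the stage is successful with probability at least $4q$.

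\medskip\noindent\emph{Step 4: conclusion.}
By comparison with a binomial variable, more than $5/q$ stages are successful except with probability $e^{5/q}e^{-qN/2}$. In that case one of (a), (b), (c) holds at time $n-N$.

On $\{\zeta>1\}$, alternative (a) has probability $o(1)$ by \eqref{eq:accident}. Under (b), the martingale property of $z$ shows that $A_{n-N}$ is firm, except with probability $2^{10}n\eps=o(1)$. Under (c) with no accident, the collected elements which have not been lost have measure greater than $4r$. Each of them has $u_\gamma\le\eps$ and $v_\gamma\le\eps$ at time $n-N$, so $A_{n-N}$ is wide.
\end{proof}

\subsection{The contraction}

\begin{proposition}\label{prop:window}
There are absolute constants $c,C>0$ such that for all finite $S$ and all $t\ge n$,
\[
\P^S(t<\zeta\le t+1)\ \le\ \eta\,\delta,\qquad\text{where }\ \eta=CNe^{-cN}+o(1).
\]
\end{proposition}

\begin{proof}
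Call $B$ \emph{good} if $\P^B(\zeta\le N)\le16N\delta$ and $\P^B(W_\Omega(A_N)>r)\le1/4$. By Lemma~\ref{lem:hazard}(ii), \eqref{eq:quant} and Markov's inequality, $\nu(B\text{ is good})\ge1/2$. Translates of good sets are good.

Let $B$ be good. We have
\[
\int\P^B\big(\gamma\Omega\text{ cuts }A_N,\ W_\Omega(A_N)\le r\big)\,d\m(\gamma)\ \le\ r ,
\]
and the integrand is at least $1/4$ whenever $\P^B(\gamma\Omega\text{ cuts }A_N)\ge1/2$. So such $\gamma$ have measure at most $4r$.

Suppose now that $S'\supset B$ is wide. Then there is a wall $\gamma\Omega$ which cuts $A^B_N$ with probability less than $1/2$, while $A^{S'}_N$ misses each of its two sides with probability at most $\eps$. One of the two sides is missed by $A^B_N$ with probability at least $1/4$. Taking that side as $Y$ in Lemma~\ref{lem:TP} gives
\begin{equation}\label{eq:gain}
\P^{S'}(\zeta\le N)\ \le\ 64N\eps\,\delta .
\end{equation}
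The same bound holds trivially if $S'$ is firm.

Let $\mathcal E$ be the event that at some ring in $(t-N+1,t-1]$ the process contains a good set and is firm or wide. Applying \eqref{eq:gain} at the first such ring gives $\P^S(\mathcal E,\ \zeta\le t+1)\le64N\eps\delta$.

Next use Lemma~\ref{lem:hazard}(iv) with $2k=N-2$. Also bound, by Proposition~\ref{prop:spread}, the expected number of rings in this interval at which the process is alive but neither firm nor wide. This gives
\[
\P^S(\mathcal E^c,\ \zeta>t-1)\ \le\ 2e^{-(N-2)/8}+N\big(Ce^{-cN}+o(1)\big).
\]
This event is determined at time $t-1$. Given it, $\{t<\zeta\le t+1\}$ has probability at most $4\delta$ by Lemma~\ref{lem:hazard}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Let $M=192n^2$ and $b=1/M$. In the present time units, $\hr(a/M)\,\delta(a/M)=\E^o(b\zeta e^{-b\zeta})$. The event $\{\zeta\le2\}$ contributes at most $e^2b\,\E^o(\zeta e^{-\zeta})=e^2b\,\delta\hr$ to this expectation.

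For an integer $i\ge2$, use the Markov property at time $1$ and \eqref{eq:easy}. Then $\P^o(i<\zeta\le i+1)$ is at most $8\delta\hr$ by Lemma~\ref{lem:hazard}(i). For $i>n$ it is at most $2\eta\delta\hr$ by Proposition~\ref{prop:window}. On this event $b\zeta e^{-b\zeta}\le b(i+1)e^{-bi}$, and $\sum_{i\ge0}b(i+1)e^{-bi}\le4/b$. Therefore
\[
\E^o(b\zeta e^{-b\zeta})\ \le\ \big(24n^2/M+8\eta M\big)\,\delta\,\hr .
\]
If $M\delta\le1/2$, then $\hr(a/M)\ge\hr/2$ by Lemma~\ref{lem:hazard}(iii), and so
\[
\delta(a/M)\ \le\ \big(\tfrac14+16\eta M\big)\,\delta .
\]
Since $M$ is a polynomial in $N$, we can choose first $N$ and then $\kappa\le1/(4M)$ so that $16\eta M\le1/4$ whenever $\delta\le\kappa$. Both choices are absolute.
\end{proof}

\section{Analysis: from the key inequality to the critical behavior}\label{sec:analysis}

We return to the original unit of time. For fixed $t$, the function $\rho_\lambda(t)$ is continuous in $\lambda$. To prove Theorem~\ref{thm:main} it therefore suffices to bound $\rho_\lambda(t)$ by $Ct^{-\kappa}$ uniformly in $\lambda\in[\lambda_c/2,\lambda_c)$. Fix such a $\lambda$.

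\subsection{Graphs which satisfy the F{\o}lner condition}

\begin{proof}[Proof of Theorem~\ref{thm:main} under (F)]
Take $I=[\lambda_c/2,\lambda_c]$ in Theorem~\ref{thm:key}, and suppose that $\delta(a)\le\kappa$ for some $a\le a_0$. Then $\delta(a/M^i)\le2^{-i}\kappa$ for all $i\ge0$. By Lemma~\ref{lem:hazard}(iii),
\[
\theta_+(\lambda)=\lim_{i\to\infty}\hr(a/M^i)\ \ge\ \hr(a)\prod_{i\ge0}\big(1-2^{-i}M\kappa\big)\ \ge\ \hr(a)/2\ >\ 0 .
\]
This contradicts $\lambda<\lambda_c$. So $\delta(a)>\kappa$ for all $a\le a_0$, and integrating \eqref{eq:delta} gives $\hr(a)\le(a/a_0)^\kappa$. Hence $\rho_\lambda(t)\le2\hr(1/t)\le2(a_0t)^{-\kappa}$ for $t\ge1/a_0$. For smaller $t$ this bound is trivial.
\end{proof}

\subsection{Graphs which do not}

When (F) fails there are no useful walls, but distant infections rarely meet. We exploit this through a superharmonic function, in the spirit of Swart~\cite{Sw,Sw2}. Since $\chi=\chi(\lambda)<\infty$, we can define
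\[
g(S)=\frac1\chi\,\E\int_0^\infty|A^S_t|\,dt,\qquad
D(S,S')=\frac1\chi\,\E\int_0^\infty|A^S_t\cap A^{S'}_t|\,dt=g(S)+g(S')-g(S\cup S').
\]
Both functions are increasing and $\Gamma$-invariant, and $g(A^S_t)$ and $D(A^S_t,A^{S'}_t)$ are nonnegative supermartingales. Also $g(\{x\})=1$, and $D(S,S')\ge1$ if $S\cap S'\ne\emptyset$.

\begin{lemma}\label{lem:pair}
If (F) fails, there is $\xi\in(0,1)$, independent of $\lambda$, with the following property. For every $\ell\ge1$ some $y\in\Lambda_\ell(o)$ has $D(\{o\},\{y\})\le\xi^\ell$.
\end{lemma}

\begin{proof}
Let $P$ be the nearest-neighbor random walk with $P(x,y)$ proportional to $\sqrt{w(y)/w(x)}$. It is $\Gamma$-invariant and reversible with respect to $w$. Its conductances $w(x)P(x,y)$ are comparable to $w(x)$, so the failure of (F) means that its Cheeger constant is positive. By Cheeger's inequality \cite[Theorem 6.7]{LP}, $\xi=\|P\|_{\ell^2(w)}<1$.

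For a diagonally invariant function $f\ge0$, the mass transport principle \cite{BLPS} states that $w(o)\sum_zf(o,z)=\sum_xw(x)f(x,o)$. With $Y_t=\{x:o\in A^x_t\}$ it gives
\[
w(o)\,\chi\sum_yP^\ell(o,y)\,D(\{o\},\{y\})=\int_0^\infty\E\,\langle1_{Y_t},P^\ell1_{Y_t}\rangle_w\,dt
\ \le\ \xi^\ell\int_0^\infty\E\,w(Y_t)\,dt=\xi^\ell\,w(o)\,\chi .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} when (F) fails]
By following a path and using Harris' inequality, we find $\sigma>0$, independent of $\lambda$, such that $\P^o(\{o,y\}\subset A_\ell)\ge\xi^{\sigma\ell}$ for all $\ell\ge1$ and $y\in\Lambda_\ell(o)$. Choose $\kappa>0$ with $171^\kappa\le10/9$ and $\kappa(2\sigma+3)\le1/2$.

Since $\rho=\rho_\lambda$ decays exponentially, $t^\kappa\rho(t)$ attains its maximum at some time $t$. We show that this maximum is bounded independently of $\lambda$. Suppose that it is large. Then $t$ is large and $\rho(t)\ge t^{-\kappa}$. Put $s=t/171$ and $\rho_*=\rho(s)$. By maximality, $\rho(u)\le\rho(t)(t/u)^\kappa$ for all $u>0$. Hence
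\begin{equation}\label{eq:flat}
\rho(t)\ge0.9\,\rho_*,\qquad\int_0^s\rho(u)^2\,du\le2s\rho_*^2 .
\end{equation}
Let $H\ge1$ be a median of $g(A^o_s)$ conditioned on $\zeta>s$. Let $\ell$ be the least integer with $\xi^\ell\le\rho_*^2/100$, and take $y$ from Lemma~\ref{lem:pair}.

A \emph{trial} from a site $x$ has two phases. First run the infection from $x$ for time $\ell$. The trial ends there unless it then contains both $x$ and $\gamma_xy$, which happens with some probability $p_1\ge\xi^{\sigma\ell}$. In the second phase follow the two infections started from these sites, until one of them dies, or they share a site, or time $s$ has passed. The trial \emph{succeeds} if time $s$ is reached and their union has $g\ge1.9H$.

In the second phase, by Harris' inequality, both infections have $g\ge H$ after time $s$ with probability at least $\rho_*^2/4$. By the maximal inequality, their overlap $D$ ever reaches $1/10$ with probability at most $\rho_*^2/10$. So a trial succeeds with probability at least $p_1\rho_*^2/8$.

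Until they share a site the two infections evolve as independent copies. By \eqref{eq:flat}, a trial therefore has mean duration at most $\ell+2p_1s\rho_*^2$. By Wald's identity, the mean time to the first success in a sequence of independent trials is at most
\[
\frac{8\ell}{p_1\rho_*^2}+16s\ \le\ C\rho_*^{-2\sigma-3}+16s\ \le\ Ct^{1/2}+16s\ \le\ 17s .
\]

Start the process from any finite $S$. Run trials one after another, each from a currently infected site, or from $o$ if there is none. They are independent and identically distributed. With probability at least $0.9$ one of them has succeeded by time $170s$. If also $\zeta>170s$, then $g(A_u)\ge1.9H$ for some $u$. The maximal inequality now gives
\[
\P^S(\zeta>170s)\ \le\ 0.1+\frac{g(S)}{1.9H}\ \le\ 0.63\qquad\text{whenever }g(S)\le H .
\]
By the Markov property at time $s$, $\rho(t)\le\frac12(1+0.63)\rho_*$. This contradicts \eqref{eq:flat}.
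\end{proof}

\subsection{The vicinity of the critical point}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
(i) The case $\lambda=\lambda_c$ follows from \eqref{eq:main}, so let $\lambda>\lambda_c$. After a change of time scale, the process has infection parameter $\lambda_c$ and healing rate $1-\beta$, where $\beta=1-\lambda_c/\lambda$. Adding healing marks at rate $\beta$ turns it into the critical process. A given infection path avoids the new marks up to time $t$ with probability $e^{-\beta t}$. Hence
\begin{equation}\label{eq:beta}
\theta_+(\lambda)\ \le\ e^{\beta t}\rho_{\lambda_c}(t).
\end{equation}
Take $t=1/\beta$ and use \eqref{eq:main}.

For (ii) and (iii) we adapt the stochastic comparison of Vanneuville~\cite{V}; see also \cite{Hu}. Let $\varphi(S)$ be either $a1_{\{S\ne\emptyset\}}$ or $h|S|$. At $\lambda_c$ define
\[
u(S)=\E^S\exp\Big(-\int_0^\infty\varphi(A_t)\,dt\Big),\qquad\alpha=1-u(\{o\}).
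\]
Then $L_{\lambda_c}u=\varphi u$, where $L_\lambda$ is the generator. By the subadditivity of $\varphi$ and Harris' inequality,
\[
(1-\alpha)\,u(S)\ \le\ u(S\cup\{x\})\ \le\ u(S).
\]
Multiply the rate of each jump $S\to S'$ by $u(S')/u(S)$. The resulting generator maps $1/u$ to $-\varphi/u$. Its infection rates are at least $1-\alpha$ times the critical ones, and its healing rates are at most $1/(1-\alpha)$. Since $1/u$ is increasing,
\[
L_{\lambda'}(1/u)\ \le\ -(1-\alpha)\,\varphi/u,\qquad\text{where }\lambda'=(1-\alpha)^2\lambda_c .
\]
So at $\lambda'$ the process $\exp\big((1-\alpha)\int_0^t\varphi(A_s)\,ds\big)/u(A_t)$ is a nonnegative supermartingale. As $1/u\ge1$,
\begin{equation}\label{eq:expmom}
\E^o_{\lambda'}\exp\Big((1-\alpha)\int_0^\infty\varphi(A_t)\,dt\Big)\ \le\ \frac1{1-\alpha}.
\end{equation}
If $\alpha\le(\lambda_c-\lambda)/(2\lambda_c)$, then $\alpha\le1/2$ and $\lambda'\ge\lambda$.

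(ii) For $\varphi=a1_{\{S\neq\emptyset\}}$ we have $\alpha=\hr(a)\le Ca^\kappa$ by \eqref{eq:main}. So we may take $a=c(\lambda_c-\lambda)^{1/\kappa}$, and \eqref{eq:expmom} gives $\rho_\lambda(t)\le2e^{-at/2}$.

(iii) Let $|x|$ be the distance from $o$. Comparison with a branching random walk gives $\E^o\sum_{x\in A_t}e^{c|x|}\le e^{Ct}$ for some $c>0$. Hence $\E^o|A_t|\le C(1+t)^d$ at $\lambda_c$. For $h\le1$ and $t=h^{-1/(d+2)}$,
\[
\theta(\lambda_c,h)\ \le\ \rho_{\lambda_c}(t)+h\int_0^t\E^o|A_s|\,ds\ \le\ Ch^{\kappa/(d+2)} .
\]
For $\varphi=h|S|$ we have $\alpha=\theta(\lambda_c,h)$. So we may take $h=c(\lambda_c-\lambda)^{(d+2)/\kappa}$, and \eqref{eq:expmom} gives $\chi(\lambda)\le2/h$.
\end{proof}

\section{Remarks}

\noindent{\em 1.} Combining \eqref{eq:beta} with the lower bound on $\theta_+$ from \cite{AJ} gives $\rho_{\lambda_c}(t)\ge c/t$ for large $t$. So the critical survival probability also lies between two powers. The absolute constant $\kappa$ produced by our proof is extremely small, and we have not tried to improve it.

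\smallskip\noindent{\em 2.} Under (F) the proof gives more than \eqref{eq:main}. At $\lambda_c$ the local exponent satisfies $\delta(a)>\kappa$ at \emph{every} scale $a\le a_0$, since otherwise the argument of Section~4.1 would give $\theta_+(\lambda_c)>0$.

\smallskip\noindent{\em 3.} By additivity, the process with parameter $\lambda_c$ restricted to any set of $L$ sites is extinct by time $CL^{1/\kappa}$ with probability at least $1/2$. So finite regions are never metastable at criticality.

\smallskip\noindent{\em 4.} Two things are not proved here. When (F) fails, our exponent depends on the model through $\sigma$. Also, the bounds on $\chi$ and $\theta(\lambda_c,h)$ are obtained only under polynomial growth. They would follow on any transitive graph from a polynomial bound on $\E^o|A_t|$ at $\lambda_c$.

\appendix

\section{Proof of the correlation inequality}\label{app:TP}

\begin{proof}[Proof of Lemma~\ref{lem:TP}]
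Let $h_t(S,Y)=\P^S(A_t\cap Y=\emptyset)$. We show that
\begin{equation}\label{eq:four}
h_t(S,Y)\,h_t(S',Y')\ \le\ h_t(S\cup S',Y\cap Y')\,h_t(S\cap S',Y\cup Y').
\end{equation}
The lemma is the case $S'=B$, with the targets $V$ and $Y$.

Consider first a discrete-time chain on a finite set of sites. At each step, ordered pairs $(x,y)$ are open independently, and the new state is the set of endpoints of open pairs starting in the old one. For this chain we prove \eqref{eq:four} by induction on $t$. The case $t=0$ is immediate.

In the first step let $X$ and $X'$ be the images of $S\setminus S'$ and $S'\setminus S$. Let $Z(\omega)$ be the image of $S\cap S'$, where $\omega$ records the open pairs starting in that set. These three images are independent. Since $h_t$ is decreasing in its first argument, the induction hypothesis gives
\begin{multline*}
h_t(X\cup Z(\omega),Y)\ h_t(X'\cup Z(\omega'),Y')\\
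\le\ h_t(X\cup X'\cup Z(\omega\vee\omega'),Y\cap Y')\ h_t(Z(\omega\wedge\omega'),Y\cup Y').
\end{multline*}
The four functions theorem \cite{AD} states that if nonnegative functions satisfy $f_1(\omega)f_2(\omega')\le f_3(\omega\vee\omega')f_4(\omega\wedge\omega')$, then $\E f_1\,\E f_2\le\E f_3\,\E f_4$ under any product measure. Applying it, and then averaging over $X$ and $X'$, gives \eqref{eq:four} at time $t+1$.

Now let $(x,x)$ be open with probability $1-\Delta$, and $(x,y)$ with probability $\lambda J_{x,y}\Delta$. As the time step $\Delta$ tends to zero, the chain converges to the contact process on the finite set. Finally let the finite set increase to $V$.
\end{proof}

\section{Long-lived infections contain a ball}\label{app:ND}

We prove \eqref{eq:ND} for $\lambda\in I$ and small $a$, working in the original unit of time.

A set of more than $L$ sites contains many sites whose balls of radius one are disjoint. In unit time each of these sites fills its ball, using only marks and arrows inside that ball, independently and with probability bounded below. So we can fix $L$ such that $A_1^S$ contains a ball of radius one with probability at least $7/8$ whenever $|S|>L$.

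A nonempty set of at most $L$ sites dies within unit time with probability at least some $c_L>0$. Hence, for every $S$,
\[
\int_0^\infty\P^S(1\le|A_t|\le L)\,dt\ \le\ \frac1{c_L}\int_0^\infty\P^S(t<\zeta\le t+1)\,dt\ \le\ \frac1{c_L}.
\]
By considering the state at time $T-1$, we see that the left side of \eqref{eq:ND} is at most $a+a/c_L+1/8$. This is at most $1/4$ for small $a$, uniformly in $\lambda\in I$.

\end{document}
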